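# The Lifshits–Krein trace formula for normal operators and commuting tuples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lifshits–Krein trace formula for any two commuting $d$-tuples of self-adjoint operators with trace class differences, and in particular for normal operators. This answers a question of Aleksandrov, Peller and Potapov. For matrices, it shows that the eigenvalues of two normal matrices can be paired with total displacement at most an absolute constant times the trace norm of their difference.

## 1. Introduction

Krein [K] used the perturbation determinant to prove that, for self-adjoint $A,B$ with $A-B$ in the trace class $S_1$,
$$\operatorname{tr}(f(A)-f(B))=\int f'\xi,\qquad \|\xi\|_{L^1}\le\|A-B\|_1 .$$
Malamud and Neidhardt [MN] extended this method to singular perturbations and to pairs of dissipative operators. Their work was completed in [MNP]. These non-self-adjoint formulas concern holomorphic $f$. For normal operators one wants a formula for all smooth functions of two real variables.

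**Previous results.** Aleksandrov, Peller and Potapov [APP] showed that no such formula exists for functions of noncommuting pairs, and asked about commuting ones. The problem is stated for $d$-tuples in [CGPU]. There Chattopadhyay, Giri, Pradhan and Usachev solve it when the perturbations $A_k-B_k$ commute with each other, so that the segment from $B$ to $A$ consists of commuting tuples. Skripka [Sk] had earlier results for analytic functions. For general tuples and Lipschitz $f$, the difference $f(A)-f(B)$ lies in the weak trace class [CSZ]. For $n\times n$ matrices this bounds the trace with an extra factor $\log n$.

The matrix version is a classical question on spectral variation. Lidskii's theorem [L] gives the trace norm bound for Hermitian matrices. For general normal matrices, dimension-free bounds are known in the Hilbert–Schmidt norm [HW] and the operator norm [BDM]. In the trace norm they were known, to my knowledge, only under extra assumptions: both matrices unitary [BDM], one Hermitian [BE], or the difference normal [B]. The constant cannot be $1$ [Su].

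**New results.** We remove the extra assumptions. A *commuting tuple* is a tuple of self-adjoint operators, possibly unbounded, with commuting spectral measures.

**Theorem 1.** Let $A,B$ be commuting $d$-tuples with $A_k=B_k+V_k$ and $V_k\in S_1$. Let $\mathcal K$ be the closed convex hull of their joint spectra. There are real measures $\nu_1,\dots,\nu_d$ on $\mathcal K$ with $\sum\|\nu_k\|\le C_d\sum\|V_k\|_1$ such that, for every Schwartz function $f$,
$$\operatorname{tr}\big(f(A)-f(B)\big)=\sum_{k=1}^d\int\partial_kf\,d\nu_k .$$
For bounded tuples the formula therefore holds for all $f\in C^\infty(\mathbb R^d)$.

**Theorem 2.** There is an absolute constant $C$ such that the eigenvalues of any two normal $n\times n$ matrices $N_0,N_1$ can be numbered so that
$$\sum_{j=1}^n|\lambda_j(N_1)-\lambda_j(N_0)|\le C\|N_1-N_0\|_1 .$$

**Corollary 3.** Let $N_0,N_1$ be bounded normal operators with $N_1-N_0\in S_1$, and let $\Delta(z)=\det\big((N_1-z)(N_0-z)^{-1}\big)$. There is a compactly supported complex measure $\nu$ with $\|\nu\|\le C\|N_1-N_0\|_1$ such that, for almost every $z$ in the common resolvent set,
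$$\log|\Delta(z)|=\operatorname{Re}\int\frac{d\nu(\zeta)}{\zeta-z}.$$

Applied to resolvents, these results also cover singular perturbations, that is, unbounded normal operators with trace class resolvent difference. All three follow from one matrix inequality.

**Theorem 4.** Let $A,B$ be commuting $d$-tuples of Hermitian matrices, $U$ a matrix of compatible size, and $f:\mathbb R^d\to\mathbb R$ a Lipschitz function. Then
$$\big|\operatorname{tr}U^*(f(A)U-Uf(B))\big|\le C_d\operatorname{Lip}(f)\,\|U\|\sum_k\|A_kU-UB_k\|_1 .$$

The proof uses compactness and gives no explicit value of $C_d$.

**Method.** At most positions and scales, $U$ resembles a direct sum of Hilbert transforms on straight lines, and $f$ is almost affine along those lines. Both errors are square summable over positions and scales, and the trace is a sum of products of two errors.

This strategy comes from the harmonic analysis of Calderón's commutator [C], Dorronsoro's theorem [D] and quantitative rectifiability [J], [DS], although we use none of those theorems. Identity (2.2) below is a form of Livšic's vessel condition [LKMV]. We use the Powers–Størmer inequality [PS]: $\|P^{1/2}-P'^{1/2}\|_2^2\le\|P-P'\|_1$ for $P,P'\ge0$.

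## 2. Localisation

Sections 2–7 prove Theorem 4. We may assume $d\ge2$, $\|U\|\le1$ and $\operatorname{Lip}f\le1$. Put
$$X_k=A_k\oplus B_k,\quad T=\begin{pmatrix}0&U\\U^*&0\end{pmatrix},\quad\Gamma=1\oplus(-1),\quad V_k=i[X_k,T],\quad M=\sum_k\|V_k\|_1 .$$
Call $(X,T,\Gamma,f)$ a *system*. We must show that $\Lambda=\operatorname{tr}(\Gamma f(X)T^2)$ is $O(M)$. Constants may depend on $d$ and on fixed auxiliary functions, but never on the system.

Let $Q=[-2,2)^d$ and $\Omega=(-1,1)^d$. A *test function* is a real element of $C_c^\infty(\Omega)$. For $g=(z,r)\in\mathbb R^d\times(0,\infty)$, let $\mathcal H_g$ be the spectral subspace of $X$ for $z+rQ$. The *local system* on $\mathcal H_g$ consists of $(X-z)/r$, the compressions of $T$ and $\Gamma$, and the function $(f(z+rx)-f(z))/r$.

From now on $X,T,V,f$ denote these local objects, and the dependence on $g$ is suppressed. The numbers $M$ and $\Lambda$ remain global.

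Put $d\mu=r^{-d}dz\,dr$. For families of matrices indexed by $g$, let
$$\langle S,S'\rangle=\operatorname{Re}\int\operatorname{tr}(S^*S')\,d\mu,\qquad\|S\|_*^2=\langle S,S\rangle .$$
We use two notions of negligible error:

- For matrix families, $S\approx S'$ means $\|S-S'\|_*\le CM^{1/2}$.
- For scalar families, $s\sim s'$ means $\int|s-s'|\,d\mu\le CM$.

Thus $S\approx0$ and $S'\approx0$ imply $\operatorname{tr}SS'\sim0$. For matrix families, $O(\cdot)$ refers to $\|\cdot\|_*$.

### Local data

Let $\rho=(\sum V_k^2)^{1/2}$ and $\beta=\rho^{1/2}$. These are uniformly bounded. Also $\|\rho\|_*<\infty$, because $\rho=0$ for small $r$, while for large $r$ it is $O(1/r)$ and vanishes outside a set of $z$ of volume $O(r^d)$. We use only the finiteness of this norm.

By polar decomposition, $V_k=Y_k\rho$ with $\sum Y_k^*Y_k=1$. Since $|V_k|\le\rho$, there are Hermitian contractions $\sigma_k$, vanishing on $\ker\rho$, with
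$$V_k=\beta\sigma_k\beta,\qquad\beta\sigma_k=Y_k\beta .$$
The matrix $\Gamma$ commutes with $\beta$ and anticommutes with $\sigma_k$. Put $|\sigma|^2=\sum\sigma_k^2$. A *word* is a possibly empty product of the $\sigma_k$.

Let $E_x$ be the joint eigenprojections of $X$, and put
$$w_x=\beta E_x\beta,\quad w(h)=\beta h(X)\beta,\quad p(x,x')=\operatorname{tr}(E_xTE_{x'}T),\quad y=x-x'.$$
Then
$$w_x\sigma_kw_{x'}=iy_k\,\beta E_xTE_{x'}\beta,\qquad\operatorname{tr}(w_x\sigma_kw_{x'}\sigma_l)=y_ky_l\,p(x,x').\tag{2.1}$$
For orientation: if $T$ is the Hilbert transform on a line with unit direction $n$, then $\sigma=\pm n$ and $w(h)$ is a multiple of the integral of $h$ over the line.

Since $[X_k,V_l]=[X_l,V_k]$, the matrix $X_kV_l-X_lV_k=(X_kY_l-X_lY_k)\rho$ is Hermitian. Its square is at most $C\rho^2$. So it equals $\beta\gamma_{kl}\beta$, with $\gamma_{kl}$ Hermitian, uniformly bounded and zero on $\ker\rho$. Hence
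$$\beta\gamma_{kl}=X_k\beta\sigma_l-X_l\beta\sigma_k.\tag{2.2}$$

For a bounded kernel $\Phi$ supported in $\Omega\times\Omega$, let $\bar\Phi(y)=\int\Phi(x+y,x)\,dx$. A change of variables gives, for $j=0,1,2$,
$$\int\sum_{x\ne x'}\Phi(x,x')(f(x)-f(x'))^j|y|^2p\;d\mu=\sum_{a\ne a'}p(a,a')\frac{(f(a)-f(a'))^j}{|a-a'|^{j-1}}\int_0^\infty\bar\Phi(tn)\,t^jdt .\tag{2.3}$$
The right side refers to the original system, with $n=(a-a')/|a-a'|$. The same formula holds with $p$ replaced by the real antisymmetric kernel $p^\Gamma(x,x')=\operatorname{tr}(\Gamma E_xTE_{x'}T)$.

### Comparing two scales

Let $v+\lambda Q\subset Q$, with $v,\lambda$ rational. Put $g^\circ=(z+rv,\lambda r)$, and mark objects attached to $g^\circ$ by $^\circ$. Let $P$ be the projection of $\mathcal H_g$ onto $\mathcal H_{g^\circ}$. For any nonnegative function $s$,
$$\int s(g^\circ)\,d\mu(g)=\lambda^{d-1}\int s\,d\mu.\tag{2.4}$$

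**Lemma 2.1.** There are coisometries $u:\mathcal H_g\to\mathcal H_{g^\circ}$ such that, for every word $c$,
$$P\beta\,c(\sigma)\approx c(Y^\circ)P\beta\approx\lambda^{1/2}\beta^\circ c(\sigma^\circ)\,u .$$

*Proof.* Complete $v+\lambda Q$ to a finite partition of $Q$ into cubes $v_i+\lambda_iQ$, with corresponding objects $P_i,Y^{(i)},\rho^{(i)}$. Since $P_iV_kP_i=\lambda_iY_k^{(i)}\rho^{(i)}$,
$$\varepsilon^2:=\sum_{i,k}\|P_iY_k\beta-Y_k^{(i)}P_i\beta\|_2^2=2\Big(\operatorname{tr}\rho-\sum_i\lambda_i\operatorname{tr}\rho^{(i)}\Big).$$
Let $\alpha(r)=r^{1-d}\int\operatorname{tr}\rho\,dz$. The inequality $\|PSP\|_1\le\operatorname{tr}P|S|$, valid for Hermitian $S$ and any projection $P$, gives $0\le\alpha\le4^dM$. As $\sum\lambda_i^d=1$, the following integral telescopes:
$$\int\varepsilon^2d\mu=2\int_0^\infty\Big(\alpha(r)-\sum_i\lambda_i^d\alpha(\lambda_ir)\Big)\frac{dr}r\le CM\sum_i\lambda_i^d\log\frac1{\lambda_i}.\tag{2.5}$$
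So $P\beta\sigma_k\approx Y_k^\circ P\beta$. The first relation follows by induction on the length of $c$.

Put $\tilde\beta=\sum Y_k^{\circ*}PY_k\beta$ and $\beta_\pm=(\tilde\beta\pm P\beta)/2$. Then $\|\beta_-\|_2\le\varepsilon/2$ and $\tilde\beta(P\beta)^*=\lambda\rho^\circ$. Thus $\beta_+\beta_+^*-\beta_-\beta_-^*=\lambda\rho^\circ$.

Write $\beta_+=(\beta_+\beta_+^*)^{1/2}u$ with $uu^*=1$. Powers–Størmer gives $\|P\beta-\lambda^{1/2}\beta^\circ u\|_2\le\varepsilon$. Finally, $c(Y^\circ)\beta^\circ=\beta^\circ c(\sigma^\circ)$. ∎

The matrices $Y$ and $u$ can be chosen to depend only on which eigenvalues lie in the cubes involved, so all our families are measurable.

**Lemma 2.2.**

(a) If $h=h_g$ is uniformly bounded and uniformly Lipschitz, then $\sum_k\sigma_kw(h)\sigma_k\approx w(h)$.

(b) For every word $c$, we have $\beta c\gamma_{kl}\approx X_k\beta c\sigma_l-X_l\beta c\sigma_k$.

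*Proof.* (a) Write $h=\sum_{j\ge0}h_j$, where $h_j$ is constant on the dyadic subcubes of $Q$ of generation $j$ and $|h_j|\le C2^{-j}$. For that partition put $\hat Y_k=\bigoplus_iY_k^{(i)}$. Then
$$\sum_k\sigma_kw(h_j)\sigma_k=\sum_k(Y_k\beta)^*h_j\,Y_k\beta,\qquad w(h_j)=\sum_k(\hat Y_k\beta)^*h_j\,\hat Y_k\beta .$$
By (2.5) the difference is $O(2^{-j}(jM)^{1/2})$. Sum over $j$.

(b) Let $\mathcal E$ be the left side minus the right side. Consider one of the $2^d$ dyadic subcubes with $\lambda=1/2$. On it $X=v+\lambda X^\circ$. By Lemma 2.1 and (2.2),
$$P\beta c\gamma_{kl}\approx c(Y^\circ)(X_kP\beta\sigma_l-X_lP\beta\sigma_k)\approx\lambda^{1/2}\beta^\circ c(\sigma^\circ)\big(\lambda\gamma_{kl}^\circ+v_k\sigma_l^\circ-v_l\sigma_k^\circ\big)u .$$
Apply Lemma 2.1 to the other two terms of $P\mathcal E$. The terms containing $v$ cancel, leaving $P\mathcal E\approx\lambda^{3/2}\mathcal E^\circ u$.

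Summing squares over the subcubes and using (2.4) gives $\|\mathcal E\|_*\le\frac12\|\mathcal E\|_*+CM^{1/2}$. The same estimate holds with integration restricted to $r\le r_0$, where the norms are finite. Let $r_0\to\infty$. ∎

For real $h$, define the skew-Hermitian matrices
$$Z_{kl}(h)=\sigma_kw(h)\sigma_l-\sigma_lw(h)\sigma_k .$$

**Lemma 2.3.** Let $h\ge0$ be as in Lemma 2.2(a). Put $w=w(h)$ and $\eta=M^{1/2}+\sum_{k,l,m}\|Z_{kl}(h)\sigma_m\|_*$. Then $Z_{kl}(h)$, $[\sigma_k,w]$, $w[\sigma_k,\sigma_l]$ and $w(|\sigma|^2-1)$ are all $O(\eta)$.

*Proof.* Write $\doteq$ for equality up to $O(\eta)$. Take anticommuting Hermitian unitaries $\kappa_1,\dots,\kappa_d$ whose ordered products are orthogonal for the trace inner product. Put $s=\sum\sigma_k\otimes\kappa_k$, $S=s^2$ and $w_1=sws\ge0$. By Lemma 2.2(a),
$$w_1\doteq w+\sum_{k<l}Z_{kl}\otimes\kappa_k\kappa_l .$$
Since $Z_{kl}\sigma_m\doteq0\doteq\sigma_mZ_{kl}$, we get $sw_1s\doteq w_1$, and so $Sw_1S\doteq w_1$.

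Let $H=(S-1)(S+1)^{-1}$. Then
$$Hw_1+w_1H=2(S+1)^{-1}(Sw_1S-w_1)(S+1)^{-1}.$$
Positivity of $w_1$ gives $\|Hw_1+w_1H\|_2^2\ge2\|w_1H\|_2^2$. Hence $w_1\doteq w_1S\doteq wS$.

Comparing coefficients of the identity in the second tensor factor gives $w\doteq w|\sigma|^2$. Taking adjoints gives $w\doteq|\sigma|^2w$. Therefore
$$w_1\doteq wS\doteq|\sigma|^2wS\doteq|\sigma|^2w_1\doteq|\sigma|^2w\doteq w .$$
Finally, $sw\doteq swS=w_1s\doteq ws$. Compare coefficients in $w_1\doteq w$, $wS\doteq w$ and $sw\doteq ws$. ∎

## 3. A compactness principle

Write $\Psi_{v,\lambda}(x)=\Psi((x-v)/\lambda)$. A *field of weight $a\ge0$* assigns to every system and test function $\Psi$ a matrix family $F(\Psi)$, linearly in $\Psi$. We require two properties, for some integer $q$:

1. $\|F(\Psi)\|_2\le C\|\Psi\|_{C^q}\|\rho\|_2$.
2. In the setting of Lemma 2.1, if $\Psi_{v,\lambda}$ is also a test function, then $F(\Psi_{v,\lambda})\approx\lambda^au^*F^\circ(\Psi)u$, with constant $C_{v,\lambda}\|\Psi\|_{C^q}$.

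For example, if $c,c'$ are words, then $c\,w(\Psi)\,c'$ has weight $1$ by Lemma 2.1. A field is *negligible* if $\|F(\Psi)\|_*\le C\|\Psi\|_{C^q}M^{1/2}$ for some $C$ and $q$.

**Lemma 3.1.** Let $(F_i)$ be a finite family of fields of weight $a$. There are an integer $q$ and a finite set $\mathcal F$ of test functions such that
$$\|F_i(\Psi)\|_*\le C\mathcal N\|\Psi\|_{C^q},\qquad\text{where }\ \mathcal N=M^{1/2}+\max_{j,\ \Psi'\in\mathcal F}\|F_j(\Psi')\|_* .$$
If the fields are not all negligible, there is a sequence of systems with $M/\mathcal N^2\to0$ along which
$$\mathcal N^{-2}\langle F_i(\Psi),F_j(\Psi')\rangle\to\iint\mathfrak m_{ij}(x-x')\Psi(x)\Psi'(x')\,dx\,dx' .$$
Here $\mathfrak m$ is a nonzero, real, positive definite matrix of distributions on $\mathbb R^d$, homogeneous of degree $2a-d-1$.

*Proof.* Increase $q$ so that $q>d$. Let $\mathcal N'$ be the supremum of $\|F_i(\Psi)\|_*$ over $i$ and $\|\Psi\|_{C^q}\le1$. It is finite by property 1. Choose a test function $\vartheta$ whose integer translates sum to $1$, and let $\mathcal F=\{x^\alpha\vartheta:|\alpha|<q\}$.

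For an integer $K\ge2$ write
$$\Psi=\sum_{j\in\mathbb Z^d,\ |j|_\infty\le K}(\Psi_j)_{j/K,\,1/K},\qquad\Psi_j(x)=\vartheta(x)\Psi((j+x)/K).$$
If $\|\Psi\|_{C^q}\le1$, Taylor's formula writes $\Psi_j$ as a bounded combination of elements of $\mathcal F$ plus a remainder of $C^q$ norm at most $CK^{-q}$. Property 2 and (2.4) give $\mathcal N'\le C_K\mathcal N+CK^{d-q}\mathcal N'$. Taking $K$ large proves the first claim.

If the fields are not all negligible, $\mathcal N^2/M$ is unbounded. The normalised bilinear forms are equicontinuous in $C^q$, so a subsequence converges. The limit is nonzero because $\mathcal F$ is finite.

By property 2 and (2.4), replacing $\Psi,\Psi'$ by $\Psi_{v,\lambda},\Psi'_{v,\lambda}$ multiplies the limit by $\lambda^{2a+d-1}$. By continuity this also holds for real $v,\lambda$. Rescaling therefore extends the limit to a translation invariant, homogeneous, positive semidefinite form on test functions on $\mathbb R^d$. The Schwartz kernel theorem gives $\mathfrak m$. ∎

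**Lemma 3.2.** Suppose the family in Lemma 3.1 contains $F,F\sigma_1,\dots,F\sigma_d$, and that for all words $c$,
$$F(\Psi)c\gamma_{kl}\approx F(x_k\Psi)c\sigma_l-F(x_l\Psi)c\sigma_k.\tag{3.1}$$
Let $(\mathfrak m_{kl})$ be the block of $\mathfrak m$ belonging to the fields $F\sigma_k$. Then the Fourier transform of $(\mathfrak m_{kl}+\mathfrak m_{lk})/2$ is $\partial_k\partial_l\varphi$ for a convex function $\varphi$. The measure $\Delta\varphi$ is homogeneous of degree $1-2a$, and it vanishes if $a\ge2$.

*Proof.* Move $\gamma_{kl}$ from one side to the other in $\langle F(\Psi)\gamma_{kl},F(\Psi')\sigma_m\rangle$, and use (3.1) on both sides. In the limit, $y_k\mathfrak m_{lm}=y_l\mathfrak m_{km}$.

Since $\mathfrak m_{lk}(y)=\mathfrak m_{kl}(-y)$, the symmetric part satisfies the same relation. Its Fourier transform is symmetric and curl free, hence a Hessian. It is positive semidefinite by the Bochner–Schwartz theorem.

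By homogeneity, the $\Delta\varphi$-mass of the ball $|\xi|<\epsilon$ is a constant times $\epsilon^{d+1-2a}$. Convex functions are locally Lipschitz, so this mass is $O(\epsilon^{d-1})$ as $\epsilon\to0$. For $a\ge2$ the constant must be zero. ∎

Note that $\Delta\varphi=0$ implies $\|F(\Psi)\sigma_k\|_*=o(\mathcal N)$ for all $\Psi$ and $k$.

## 4. The local systems are almost flat

Define $D(\Psi)=\sum_kw(\partial_k\Psi)\sigma_k$. This is a field of weight $0$.

**Proposition 4.1.** The field $D$ is negligible. For $h=f^j\Psi$ with $j=0,1,2$,
$$[\sigma_k,w(h)]\approx0,\qquad w(h)[\sigma_k,\sigma_l]\approx0,\qquad w(h)(|\sigma|^2-1)\approx0 .$$
For $\Psi$ supported in a fixed compact subset of $\Omega$, the constants are at most $C\|\Psi\|_{C^q}$ for some $q$.

*Proof.* **Step 1: $D$ is controlled by $Z$.** Let $\mathcal N$ be the quantity of Lemma 3.1 for the fields $Z_{kl}(\Psi)$, which have weight $1$. Every test function is a difference of nonnegative ones. So Lemma 2.3 gives $D(\Psi)^*-D(\Psi)=O(\mathcal N)$ for each $\Psi$.

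By (2.1),
$$\operatorname{tr}D(\Psi)^2=\sum_{x,x'}(y\cdot\nabla\Psi(x))(y\cdot\nabla\Psi(x'))\,p(x,x').$$
Apply (2.3) with $j=0$. Here $\bar\Phi(tn)=-\frac{d^2}{dt^2}\Xi(tn)$, where $\Xi(y)=\int\Psi(x+y)\Psi(x)\,dx$ is even. Hence $\int\operatorname{tr}D(\Psi)^2d\mu=0$. It follows that $\|D\|_*^2\le\|D\|_*\|D^*-D\|_*$, so $D(\Psi)=O(\mathcal N)$.

**Step 2: the fields $Z_{kl}$ are negligible.** Suppose not, and take the limit in Lemma 3.1. Fix one of these fields and call it $F$. Let $\mathfrak n_{kl}=-\mathfrak n_{lk}$ be the entry of $\mathfrak m$ for the pair $(F,Z_{kl})$. It is homogeneous of degree $1-d$.

With $D=D(\Psi')$, the definitions and (2.2) give
$$\sigma_lD-D^*\sigma_l=\sum_mZ_{lm}(\partial_m\Psi'),$$
$$\gamma_{kl}D-D^*\gamma_{kl}=\sum_m\big(Z_{lm}(x_k\partial_m\Psi')-Z_{km}(x_l\partial_m\Psi')\big).$$
By Lemma 2.2(b), $F$ satisfies (3.1) and its adjoint. Moving $\gamma_{kl}$ onto $F$ gives
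$$\langle F(\Psi),\gamma_{kl}D-D^*\gamma_{kl}\rangle=\langle F(x_k\Psi),\sigma_lD-D^*\sigma_l\rangle-\langle F(x_l\Psi),\sigma_kD-D^*\sigma_k\rangle+O(M^{1/2}\mathcal N).$$
In the limit this reads $\sum_m\partial_m(y_k\mathfrak n_{lm}-y_l\mathfrak n_{km})=0$. With $b_k=\sum_m\partial_m\mathfrak n_{km}$, it becomes
$$2\mathfrak n_{kl}=y_kb_l-y_lb_k .$$
Now $\operatorname{div}b=0$, and $y\cdot\nabla b=-d\,b$ by homogeneity. Taking the divergence in $l$ gives $2b_k=b_k$. So $b=0$ and $\mathfrak n=0$. As $F$ was arbitrary, $\mathfrak m=0$, a contradiction.

Step 1 and Lemma 3.1 now show that $D$ is negligible too.

**Step 3: inserting $f$.** We show successively for $j=1,2$ that the fields $Z_{kl}(f^j\Psi)$ are negligible. On a subcube, $f=f(v)+\lambda f^\circ$, and lower powers of $f$ give negligible terms. So $Z_{kl}(f^j\Psi)$ and $Z_{kl}(f^j\Psi)\sigma_m$ are fields of weight $1+j\ge2$. They satisfy (3.1) by Lemma 2.2(b).

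If they were not negligible, Lemma 3.2 would give $\|Z_{kl}(f^j\Psi)\sigma_m\|_*=o(\mathcal N)$, with $\mathcal N$ now belonging to this family. Choose a test function $\chi$ with $\chi\ge|f^j\Psi|$ for all local systems. Lemma 2.3 for $h=f^j\Psi+\chi$ gives $\|Z_{kl}(f^j\Psi)\|_*=o(\mathcal N)$. This contradicts $\mathfrak m\ne0$.

The proposition follows from Lemma 2.3, applied to $f^j\Psi+\chi$ and to $\chi$. ∎

## 5. A symbol calculus

Let $\pi$ range over the real symmetric $d\times d$ matrices. Put
$$\mathbb P=\{n\otimes n:|n|=1\},\qquad\hat\pi=\frac{y\otimes y}{|y|^2},\qquad\Pi_{kl}=\tfrac12(\sigma_k\sigma_l+\sigma_l\sigma_k).$$
For a function $\phi$ of $\pi$, define
$$\phi(\Pi)=\sum_\pi\phi(\pi)\prod_{k\le l}1_{\{\pi_{kl}\}}(\Pi_{kl}),$$
with the product taken in a fixed order.

A *symbol* is a real smooth function $\phi(x,\pi)$ with $x$-support in a compact subset of $\Omega$. Two-point symbols $\Phi(x,x',\pi)$ are defined in the same way. They are *off-diagonal* if they vanish when $|x-x'|$ is small. For $j\le2$ put
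$$W(f^j\phi)=\sum_xf(x)^jw_x\,\phi(x,\Pi),\qquad\mathsf a(\theta)=\sum_xE_x\beta\,\theta(x,\Pi).$$

### First order

The *letters* are the Hermitian matrices $\sigma_k$, $\Pi_{kl}$, $\cos(s\Pi_{kl})$ and $\sin(s\Pi_{kl})$. Proposition 4.1 gives the following rule.

**(R)** *In a product of letters and one factor $w(f^j\Psi)$, one may permute the factors and replace $|\sigma|^2$ by $1$, up to $\approx$.*

To exchange two letters, move $w$ next to them, exchange them, and move $w$ back. By Duhamel's formula the constants grow at most polynomially in the frequencies $s$.

On the region $|\pi_{kl}|\le1$, Fourier series expand every symbol into a rapidly convergent sum of products of test functions, sines and cosines. So the estimates below may be checked on such products, and their constants are bounded by $C^q$ norms of the symbols.

A symbol vanishing on $\Omega\times\mathbb P$ is a combination, with smooth coefficients, of $\operatorname{tr}\pi-1$ and the entries of $\pi^2-\pi$. By (R), $W(f^j\phi)$ therefore depends, up to $\approx$, only on the restriction of $\phi$ to $\Omega\times\mathbb P$. Also, for smooth real $h$,
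$$\mathsf a(\theta)^*f^jh\,\mathsf a(\theta)\approx W(f^jh\theta^2).$$

The following field measures how far $f$ is from being affine along the lines:
$$G(\Psi)=\sum_{k,l}w(f\,\partial_k\partial_l\Psi)\sigma_k\sigma_l .$$
Both $G$ and $G\sigma_m$ have weight $0$, because the constant $f(v)$ contributes only multiples of the negligible field $D$. The field $G$ satisfies (3.1), by Lemma 2.2(b) and (R). **From now on $\mathcal N$ belongs to the family $G,G\sigma_1,\dots,G\sigma_d$.**

Say that $\phi$ has *$j$ vanishing moments* if $\int\phi(x+tn,n\otimes n)\,t^idt=0$ for all $x$, all unit $n$ and all $i<j$. Then
$$\begin{aligned}W(\phi)&\approx0&&\text{if $\phi$ has one vanishing moment,}\\ W(f\phi)&=O(\mathcal N)&&\text{if $\phi$ has two vanishing moments.}\end{aligned}\tag{5.1}$$
Indeed, integration along lines writes $\phi$ on $\mathbb P$ as $\sum\pi_{kl}\partial_k\psi_l$ in the first case, and as $\sum\pi_{kl}\partial_k\partial_l\psi$ in the second, with symbols $\psi_l,\psi$. Rule (R) reduces the claims to the bounds for $D$ and $G$.

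### Second order

**Lemma 5.1.** Let $H=w(f^j\Psi)$ and $H'=w(f^{j'}\Psi')$, with $j,j'\le2$. The real part of the trace of a product of $H$, $H'$ and letters is independent of the order of the factors, up to $\sim$.

The same holds for $H=\Gamma w(f\Psi)$ and $H'=\sum_k\sigma_kw(\Psi')\sigma_k$, provided all the letters are functions of the $\Pi_{kl}$.

*Proof.* In both cases $H$ and $H'$ are Hermitian and obey (R) with the permitted letters. For skew-Hermitian $N$,
$$\operatorname{Re}\operatorname{tr}(NS)=\tfrac12\operatorname{tr}N(S-S^*).\tag{5.2}$$
Exchanging $H$ with an adjacent letter $b$ changes the expression by $\operatorname{Re}\operatorname{tr}([b,H]S)$, where $S$ contains $H'$. This is $\sim0$, since $[b,H]\approx0$ and $S\approx S^*$. The same holds for $H'$.

Hence the expression is $\sim\operatorname{Re}\operatorname{tr}(cHH')$, where $c$ is the product of the letters. Moving $H$ through $c$ shows that it is also $\sim\operatorname{Re}\operatorname{tr}(cH'H)$. So we may use $\frac12\operatorname{Re}\operatorname{tr}(cL)$, where $L=HH'+H'H$.

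By (5.2), exchanging adjacent letters $b,b'$ changes this by
$$\tfrac14\operatorname{tr}\big([b,b'](c_1Lc_2-c_2^*Lc_1^*)\big),$$
where $c_1,c_2$ are products of letters. We can pass from $c_1HH'c_2$ to $c_2^*HH'c_1^*$ by exchanges of adjacent factors, never exchanging $H$ with $H'$. Each exchange produces a factor $\approx0$ containing one of $H,H'$. The other one, together with $[b,b']$, gives a second factor $\approx0$. The terms with $H'H$ are treated in the same way. ∎

Fix a smooth $b(\pi)$, supported near $\mathbb P$ and equal to $(\operatorname{tr}\pi)^{1/4}$ in a smaller neighbourhood. Let $\operatorname{pr}\pi\in\mathbb P$ be the top eigenprojection of $\pi$. Symbols given on $\Omega\times\mathbb P$ are extended as follows:

- in $\mathsf a(\theta)$ we use $b(\pi)\,\theta(x,\operatorname{pr}\pi)$;
- in $W(f^j\phi)$ we use $b(\pi)^2\phi(x,\operatorname{pr}\pi)$.

A *quantisation* of $f^j\phi$ is either $W(f^j\phi)$, or $\mathsf a(\theta)^*f^jh\,\mathsf a(\theta)$ with $\phi=h(x)\theta^2$.

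**Lemma 5.2.** Let $m_i,m_i'$ be quantisations of $f^j\phi_i$ and $f^{j'}\phi_i'$. Suppose the finite or rapidly convergent sum $\Phi=\sum_i\phi_i(x,\pi)\phi_i'(x',\pi)$ is off-diagonal. Then
$$\sum_i\operatorname{Re}\operatorname{tr}(m_im_i')\sim\sum_{x\ne x'}\Phi(x,x',\hat\pi)\,f(x)^jf(x')^{j'}|y|^2p(x,x').$$

*Proof.* For off-diagonal $\Theta$ put
$$\mathcal T(\Theta)=\operatorname{Re}\sum_{x,x'}f(x)^jf(x')^{j'}\operatorname{tr}\big(w_x\Theta(x,x',\Pi)w_{x'}\big).$$
By Lemma 5.1, the left side is $\sim\mathcal T(\tilde\Phi)$, where $\tilde\Phi=b^4\,\Phi(x,x',\operatorname{pr}\pi)$. The same lemma gives
$$\mathcal T(\pi_{kl}\Theta)\sim\operatorname{Re}\sum_{x,x'}f(x)^jf(x')^{j'}\operatorname{tr}\big(w_x\Theta(x,x',\Pi)\sigma_kw_{x'}\sigma_l\big).\tag{5.3}$$

Write $\psi\equiv\psi'$ if $\mathcal T(\psi\Theta)\sim\mathcal T(\psi'\Theta)$ for all off-diagonal $\Theta$. By (2.1), the vector $(w_{x'}\sigma_lw_x)_l$ is parallel to $y$. So (5.3) gives $\pi\equiv\pi\hat\pi$. Transposing gives $\pi\equiv\hat\pi\pi$. Therefore
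$$\pi\equiv\hat\pi\pi\hat\pi=\operatorname{tr}(\pi\hat\pi)\,\hat\pi\equiv(\operatorname{tr}\pi)\,\hat\pi.\tag{5.4}$$
Also $(\operatorname{tr}\pi-1)^2\equiv0$, by placing one factor $|\sigma|^2-1$ next to each $w$.

For $s$ near $1$ we have $\tilde\Phi(x,x',s\hat\pi)=s\,\Phi(x,x',\hat\pi)$. By Taylor's formula, $\tilde\Phi-(\operatorname{tr}\pi)\Phi(x,x',\hat\pi)$ is thus a combination of $(\operatorname{tr}\pi-1)^2$ and the entries of $\pi-(\operatorname{tr}\pi)\hat\pi$, with off-diagonal coefficients. Conclude by (5.3) and (2.1). ∎

## 6. The function $f$ is almost affine along the lines

**Proposition 6.1.** $\mathcal N\le CM^{1/2}$.

*Proof.* **Step 1: approximating $f$ by an affine function.** Let $\delta=1/(20\sqrt d)$. Choose a real $\omega_0\in C_c^\infty(-3\delta,3\delta)$, positive on $[-2\delta,2\delta]$, such that $\omega=\omega_0^2$ has integral $1$. Let $(\cdot,\cdot)$ be the inner product of $L^2(\omega\,dt)$, and let $e_0=1,e_1,e_2$ be its first orthonormal polynomials.

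Fix $k$, and regard functions of one variable as functions of $t=x_k$. Put
$$\theta(x,n\otimes n)=\omega_0(x_k)\,\chi_1(x-x_kn/n_k)\,\chi_2(n_k^2).$$
The smooth cutoff $\chi_1$ equals $1$ on the ball of radius $3\sqrt d\,\delta$ and vanishes outside radius $4\sqrt d\,\delta$. The smooth cutoff $\chi_2$ vanishes below $1/(4d)$ and equals $1$ above $1/(2d)$. Then $\theta$ is a symbol, and $\chi_1\chi_2$ is constant along lines with direction $n$.

Put $\mathsf a=\mathsf a(\theta)$, $m(h)=\mathsf a^*h(X)\mathsf a$ and $m=m(1)$. In Steps 1 and 2, the indices $i,j$ run over $\{0,1\}$. For smooth real $\psi(t)$, (5.1) gives
$$m(\psi)\approx(\psi,1)\,m,\qquad m(\psi f)=\sum_i(\psi,e_i)\,m(e_if)+O(\mathcal N).\tag{6.1}$$

Since $-Cm\le m(e_if)\le Cm$, the Hermitian matrices $b_i=2\int_0^\infty e^{-sm}m(e_if)e^{-sm}ds$ are uniformly bounded. They satisfy $\{m,b_i\}=2m(e_if)$, where braces denote the anticommutator. Define
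$$\mathsf r=f\mathsf a-\sum_ie_i\,\mathsf a\,b_i,\qquad R=\mathsf r^*\mathsf r,\qquad\mathcal R^2=\int\Big(\operatorname{tr}Rm+\tfrac14\sum_i\|[m,b_i]\|_2^2\Big)d\mu<\infty .$$

We claim that $R=O(\mathcal R)$. First, $R\le C(m+\sum b_imb_i)$. Put $b_i'=(C_0^2-b_i^2)^{1/2}$, with a constant $C_0\ge2\|b_i\|$. Then $\|[m,b_i']\|_2\le\|[m,b_i]\|_2$, and
$$b_imb_i\le b_imb_i+b_i'mb_i'=C_0^2m+b_i[m,b_i]+b_i'[m,b_i'].$$
Taking the trace against $R$ gives $\|R\|_2^2\le C\operatorname{tr}Rm+C\|R\|_2\sum\|[m,b_i]\|_2$. This proves the claim. By Hölder's inequality, $\mathsf r^*\psi\,\mathsf r=O(\mathcal R)$ as well.

Expanding the product gives
$$\mathsf r^*\psi\,\mathsf r=m(\psi f^2)-\sum_i\{b_i,m(\psi e_if)\}+\sum_{i,j}b_i\,m(\psi e_ie_j)\,b_j.\tag{6.2}$$
Using (6.1) and $[m,b_i]=O(\mathcal R)$, we obtain
$$m(\psi f^2)=\sum_{i,j}(\psi,e_ie_j)\,b_imb_j+O(\mathcal R+\mathcal N).\tag{6.3}$$

**Step 2: $\mathcal R\le C\mathcal N$.** Take $\psi=1$ in (6.2), and take the trace against $m$. Use the identities
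$$e_ie_j=\delta_{ij}+\sum_{l=1,2}(e_l,e_ie_j)e_l,\qquad\operatorname{tr}(mb_imb_i)=\|m(e_if)\|_2^2-\tfrac14\|[m,b_i]\|_2^2 .$$
The integrand of $\mathcal R^2$ is then exactly
$$\operatorname{tr}\big(m(f^2)m\big)-\sum_i\|m(e_if)\|_2^2+\sum_{l=1,2}\operatorname{tr}\Big(m(e_l)\sum_{i,j}(e_l,e_ie_j)\,b_imb_j\Big).$$

Define a linear functional on kernels of finite rank by
$$\mathcal D(\psi\otimes\psi')=\int\operatorname{tr}\big[m(\psi f^2)m(\psi')-2m(\psi f)m(\psi'f)+m(\psi)m(\psi'f^2)\big]d\mu .$$
Let $K_0=\sum_{l=0}^2e_l\otimes e_l$. We have $m(e_1)\approx0$, $m(e_2)\approx0$ and $m(e_2f)=O(\mathcal N)$. So (6.3) gives
$$2\mathcal R^2=\mathcal D(K_0)+O(\mathcal N^2+\mathcal N\mathcal R).\tag{6.4}$$

Next we construct a smooth, symmetric, finite rank kernel $K(s,t)$ that vanishes near $s=t$ and reproduces quadratic polynomials as an operator on $L^2(\omega\,dt)$.

Take disjoint closed intervals $I_1,I_2\subset(-2\delta,2\delta)$. In each $I_\alpha$ choose smooth, compactly supported functions $\tilde e_{\alpha l}$ biorthogonal to $e_0,e_1,e_2$. Take smooth $\eta_1+\eta_2=1$ with $\eta_\alpha=0$ near $I_\alpha$. The kernel $L=\sum_{\alpha,l}\eta_\alpha e_l\otimes\tilde e_{\alpha l}$ vanishes near the diagonal and reproduces quadratics.

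Build $L'$ in the same way from two further intervals, disjoint from the first two. The kernel $L+L'^*-L'^*K_0L$ vanishes near the diagonal, and both it and its adjoint reproduce quadratics. Let $K$ be its symmetrisation.

Now $K-K_0=(1-K_0)K(1-K_0)$ is a finite sum of terms $\psi\otimes\psi'$ with $\psi,\psi'$ orthogonal to quadratics. By (6.1) and (6.3),
$$\mathcal D(K-K_0)=O(\mathcal N^2+\mathcal N\mathcal R).$$

By Lemma 5.2, $\mathcal D(K)$ equals the left side of (2.3) with exponent $2$, up to $O(M)$. The kernel there is $\Phi=K(x_k,x_k')\,\theta(x,\hat\pi)^2\theta(x',\hat\pi)^2$. For each $n$, the function $\bar\Phi(tn)$ is a multiple of $\bar K(tn_k)$, where
$$\bar K(s)=\int K(t+s,t)\,\omega(t+s)\,\omega(t)\,dt .$$
This function is even, and $\int s^2\bar K(s)\,ds=0$ because $K$ reproduces quadratics. Hence $\mathcal D(K)=O(M)$.

Now (6.4) gives $\mathcal R\le C\mathcal N$. By (6.3),
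$$m(\psi f^2)=O(\mathcal N)\quad\text{whenever $\psi$ is orthogonal to quadratics.}\tag{6.5}$$

**Step 3: an off-diagonal estimate for $G$.** Let $\Psi,\Psi'$ have disjoint supports in $|x|<\delta$. Write $\partial_n=n\cdot\nabla$. With $n=y/|y|$, put
$$\Phi(x,x')=\partial_n^3\Psi(x)\,\partial_n^3\Psi'(x'),\qquad I_{jj'}=\int\sum_{x\ne x'}\Phi\,f(x)^jf(x')^{j'}|y|^2p\;d\mu .$$
The function $\bar\Phi(tn)$ is the sixth derivative of a compactly supported function vanishing near $t=0$. So (2.3) gives $I_{20}-2I_{11}+I_{02}=0$.

We claim that $I_{20}=O(\mathcal NM^{1/2})$. Take a partition of unity $\sum_k\varpi_k=1$ on $\mathbb P$, with $\varpi_k$ supported in $n_k^2>1/(2d)$, and fix $k$. Parametrise the line through $x'$ with direction $n$ by $\ell(t)=x'+(t-x_k')n/n_k$. A Fourier series multiplied by a cutoff gives
$$\Psi(\ell(t))=\sum_ia_i(\ell)\,u_i(t),\qquad u_i\in C_c^\infty(-2\delta,2\delta).$$
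The coefficients $a_i$ are smooth functions of the line and decrease rapidly in $i$.

The function $\psi_i=u_i'''/\omega$ is orthogonal to quadratics. The symbol $\phi_i'=\varpi_k\,a_i\,n_k^3\,\partial_n^3\Psi'$ is even in $n$ and has one vanishing moment. The sum $\sum_i\theta^2\psi_i\otimes\phi_i'$ is off-diagonal and equals $\varpi_k\Phi$ at $\pi=\hat\pi$.

By Lemma 5.2, the contribution of $\varpi_k\Phi$ to $I_{20}$ is
$$\sum_i\langle m(\psi_if^2),W(\phi_i')\rangle+O(M).$$
The claim follows from (6.5) and (5.1). By symmetry the same bound holds for $I_{02}$, and hence for $I_{11}$.

Put $G_1(\Psi)=\sum_kG(\partial_k\Psi)\sigma_k$. Apply Lemma 5.2 to the symbols $n_l\partial_n^3\Psi$ and $n_l\partial_n^3\Psi'$, summed over $l$. By (R), both $W(fn_l\partial_n^3\Psi)$ and its adjoint are $\approx G_1(\Psi)\sigma_l$. Therefore
$$\langle G_1(\Psi),G_1(\Psi')\rangle=I_{11}+O(\mathcal NM^{1/2})=O(\mathcal NM^{1/2}).\tag{6.6}$$

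**Step 4: conclusion.** Suppose the proposition is false. Take $\mathfrak m_{kl}$ and $\varphi$ from Lemma 3.2, with $F=G$ and $a=0$.

By (6.6) and homogeneity, $\sum\partial_k\partial_l\mathfrak m_{kl}$ is supported at the origin. Its degree is $-d-3$, so it is a combination of third derivatives of the Dirac mass, and hence odd. It is also even, so it vanishes. Thus $\sum\xi_k\xi_l\partial_k\partial_l\varphi=0$.

With $E=\xi\cdot\nabla$, this says $E(E-1)\varphi=0$. Since $\Delta\varphi$ has degree $1$, applying $\Delta$ gives
$$0=(E+2)(E+1)\Delta\varphi=6\Delta\varphi .$$
So $\|G(\Psi)\sigma_k\|_*=o(\mathcal N)$. As $G\approx G|\sigma|^2$, also $\|G(\Psi)\|_*=o(\mathcal N)$. This contradicts $\mathfrak m\ne0$. ∎

## 7. Proof of Theorem 4

Choose even real $\psi,\psi'\in C_c^\infty(\mathbb R)$ with integral zero, small disjoint supports, and $\iint\psi(s)\psi'(t)|s-t|\,ds\,dt\ne0$. For example, smooth and rescale the even measures $\delta_{\pm1}-\delta_{\pm3}$ and $\delta_{\pm2}-\delta_{\pm4}$. With a bump function $\chi$ concentrated near $0$, put
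$$\phi=\psi(n\cdot x)\,\chi\big(|x|^2-(n\cdot x)^2\big),\qquad\phi'=\psi'(n\cdot x)\,\chi\big(|x|^2-(n\cdot x)^2\big).$$
Both symbols have two vanishing moments, and $\Phi=\phi\otimes\phi'$ is off-diagonal. By (5.1) and Proposition 6.1,
$$W(f\phi)\approx0,\qquad W(\phi')\approx0.\tag{7.1}$$

In the original system, $\sum p^\Gamma(a,a')(f(a)-f(a'))=2\Lambda$. So (2.3) with $j=1$ gives
$$c_0\Lambda=\int\sum_{x\ne x'}\Phi(x,x',\hat\pi)\,(f(x)-f(x'))\,|y|^2p^\Gamma\,d\mu$$
with a fixed $c_0\ne0$. Since $p^\Gamma$ is antisymmetric and the roles of $\phi,\phi'$ can be exchanged, it suffices to bound the term containing $f(x)$.

For off-diagonal $\Theta$ and polynomials $c,c'$ in $\sigma$, put
$$\tau(\Theta;c,c')=\operatorname{Re}\sum_{x,x'}f(x)\operatorname{tr}\big(\Gamma w_x\Theta(x,x',\Pi)\,c\,w_{x'}c'\big),\qquad\tau(\Theta)=\sum_k\tau(\Theta;\sigma_k,\sigma_k).$$
Since $\sum_k\operatorname{tr}(\Gamma w_x\sigma_kw_{x'}\sigma_k)=|y|^2p^\Gamma$, we must prove that $\tau(\Phi(x,x',\hat\pi))\sim0$.

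**Step 1: $\tau(\Phi)\sim0$.** By the second part of Lemma 5.1,
$$\tau(\Phi)\sim\operatorname{Re}\operatorname{tr}\Big(\Gamma W(f\phi)\sum_{x',k}\phi'(x',\Pi)\sigma_kw_{x'}\sigma_k\Big).$$
Both factors are $\approx0$, by (R) and (7.1).

It remains to replace $\pi$ by $\hat\pi$. Taylor's formula gives
$$\Phi(x,x',\hat\pi)-\Phi(x,x',\pi)=\sum_{j,l}(\hat\pi_{jl}-\pi_{jl})\,\Theta_{jl}.$$
Each $\Theta_{jl}$ is a finite sum of off-diagonal symbols of three types:
$$\phi\otimes\vartheta,\qquad\vartheta\otimes\phi',\qquad(\pi_{j'l'}-\hat\pi_{j'l'})\,\Theta'.\tag{7.2}$$
We show that $\tau((\pi_{jl}-\hat\pi_{jl})\Theta)\sim0$ for $\Theta$ of each type.

**Step 2: reduction to terms with a small factor.** Let $c$ be a word of even length. A product $S$ of $\Gamma w(f\Psi)$, functions of the $\Pi_{kl}$, and $c$ satisfies $S\approx S^*$. The matrix $Z_{jl}(\Psi')$ is skew-Hermitian and $\approx0$. So (5.2) gives
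$$\tau(\Theta;c\sigma_j,\sigma_l)\sim\tau(\Theta;c\sigma_l,\sigma_j).\tag{7.3}$$

In particular, the matrix of functionals $\tau(\,\cdot\,;\sigma_j,\sigma_l)$ is symmetric up to $\sim$. By (2.1), it is unchanged by right multiplication by $\hat\pi$. The computation (5.4) therefore gives $\tau(\Theta;\sigma_j,\sigma_l)\sim\tau(\hat\pi_{jl}\Theta)$.

Lemma 5.1 gives $\tau(\pi_{jl}\Theta)\sim\sum_k\tau(\Theta;\Pi_{jl}\sigma_k,\sigma_k)$. Using (7.3) with $c=\sigma_j\sigma_k$, we obtain
$$\tau\big((\pi_{jl}-\hat\pi_{jl})\Theta\big)\sim\sum_k\tau\big(\Theta;\Pi_{jl}\sigma_k-\sigma_j\sigma_k\sigma_l,\ \sigma_k\big)+\tau\big(\Theta;\sigma_j(|\sigma|^2-1),\ \sigma_l\big).$$
Every term has the form $\tau(\Theta;J,\sigma_k)$, where the polynomial $J$ vanishes when $\sigma$ is replaced by a scalar unit vector.

**Step 3: $\tau(\Theta;J,\sigma_k)\sim0$.** This expression is a sum of traces $\operatorname{tr}(SJS')$, in which $S$ and $S'$ each contain one factor $w$. By (R), $SJ\approx0$ and $JS'\approx0$. So changing $S$ or $S'$ by a term $\approx0$ changes the trace by a term $\sim0$. We treat the three types in (7.2).

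- Let $\Theta=\phi\otimes\vartheta$. Rule (R) makes $W(f\phi)\approx0$ a factor of $S$.

- Let $\Theta=\vartheta\otimes\phi'$. Move $\phi'(x',\Pi)$ to the left of $w_x$. It commutes with $\Gamma$, so cyclicity of the trace puts it at the right end. Then $S'=\sum_{x'}w_{x'}\sigma_k\phi'(x',\Pi)\approx W(\phi')\sigma_k\approx0$.

- For the third type, move $\Pi_{j'l'}$ in the same way and apply (R) to $S'$. This gives
$$\tau(\pi_{j'l'}\Theta';J,\sigma_k)\sim\tau(\Theta';J\sigma_k\sigma_{j'},\sigma_{l'}).$$
By (2.1), the functional $\tau(\,\cdot\,;J,\sigma_k)$ thus satisfies $\pi\equiv\pi\hat\pi$ in the sense of Lemma 5.2. It also satisfies $\operatorname{tr}\pi\equiv1$, by (R). So (5.4) gives $\pi\equiv\hat\pi$, as required.

Hence $|\Lambda|\le CM$, and Theorem 4 is proved. ∎

## 8. Proofs of the consequences

**Proof of Theorem 2.** By Birkhoff's theorem and Kantorovich duality, the least total displacement is the maximum of $\operatorname{tr}(f(N_1)-f(N_0))$ over real $f$ with $\operatorname{Lip}f\le1$. Apply Theorem 4 with $U=1$ to the real and imaginary parts. ∎

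**Proof of Theorem 1.** Theorem 4 extends to bounded tuples on a Hilbert space and $U\in S_1$. To see this, approximate $A,B$ in norm by commuting tuples with finite spectra, and $U$ in $S_1$ by finite rank operators. Then restrict to finite-dimensional reducing subspaces containing the ranges of $U$ and $U^*$.

Now let $A,B,V_k$ be as in Theorem 1, and put $M_0=\sum\|V_k\|_1$. Let $f$ be a real Schwartz function and $L=\sup_{\mathcal K}|\nabla f|$. The restriction $f|_{\mathcal K}$ has an $L$-Lipschitz extension to $\mathbb R^d$.

The common domain of the tuples is a core for $\eta\cdot A$ and $\eta\cdot B$. So Duhamel's formula holds:
$$e^{i\eta\cdot A}-e^{i\eta\cdot B}=i\int_0^1e^{i(1-s)\eta\cdot A}(\eta\cdot V)\,e^{is\eta\cdot B}ds.\tag{8.1}$$
By Fourier inversion, $D_f=f(A)-f(B)$ lies in $S_1$.

Let $\mathrm g$ be the standard Gaussian density on $\mathbb R^d$. For $\epsilon>0$ put
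$$\mathcal S(Z)=\int e^{i\xi\cdot A/\epsilon}Z\,e^{-i\xi\cdot B/\epsilon}\,\mathrm g(\xi)\,d\xi,\qquad U=1-\mathcal S(1).$$
Then $\|U\|\le2$, and $U\in S_1$ by (8.1). On the common domain, $A_kU-UB_k=V_k-\mathcal S(V_k)$. Also $f(A)U-Uf(B)=D_f-\mathcal S(D_f)$.

Cut $U$ on the left and right by the spectral projections of $A$ and $B$ for a large ball. Apply Theorem 4 and let the radius tend to infinity. This gives
$$\big|\operatorname{tr}U^*(D_f-\mathcal S(D_f))\big|\le CLM_0 .$$
Since $\mathrm g$ is even, $\operatorname{tr}(\mathcal S(1)^*D_f)=\operatorname{tr}\mathcal S(D_f)$. Hence
$$|\operatorname{tr}D_f|\le CLM_0+3\|\mathcal S(D_f)\|_1 .$$

Passing from $\mathcal S(V_k)$ to $e^{-is\eta\cdot A}\mathcal S(V_k)e^{is\eta\cdot B}$ translates $\mathrm g$ by $\epsilon s\eta$. For $0\le s\le1$, the change is at most $C\epsilon|\eta|\,\|V_k\|_1$ in trace norm. By (8.1) and Fourier inversion,
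$$\Big\|\mathcal S(D_f)-\sum_k\partial_kf(A)\,\mathcal S(V_k)\Big\|_1\le C_f\,\epsilon M_0 .$$
Letting $\epsilon\to0$ gives $|\operatorname{tr}D_f|\le CM_0\sup_{\mathcal K}|\nabla f|$.

So $\nabla f|_{\mathcal K}\mapsto\operatorname{tr}D_f$ is a bounded functional on a subspace of $C_0(\mathcal K;\mathbb R^d)$. The Hahn–Banach and Riesz theorems give the measures $\nu_k$. The formula for complex $f$ follows by linearity. ∎

**Proof of Corollary 3.** Take $\nu=\nu_1+i\nu_2$ from Theorem 1. We use the standard identity $\det(e^Se^{-S'})=e^{\operatorname{tr}(S-S')}$, valid for bounded $S,S'$ with $S-S'\in S_1$. Since $|\Delta(z)|^2=\det(|N_1-z|^2|N_0-z|^{-2})$, it gives
$$\log|\Delta(z)|=\operatorname{tr}\big(\log|N_1-z|-\log|N_0-z|\big).$$
Let $h$ be a real smooth function with compact support in the common resolvent set. Apply Theorem 1 to $f=h*\log|\cdot|$. By Fubini's theorem,
$$\int h(z)\log|\Delta(z)|\,d^2z=\int h(z)\operatorname{Re}\int\frac{d\nu(\zeta)}{\zeta-z}\,d^2z .$$
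As $h$ is arbitrary, the corollary follows. ∎

## References

[APP] A. B. Aleksandrov, V. V. Peller, D. S. Potapov, *On a trace formula for functions of noncommuting operators*, Math. Notes 106 (2019), 481–487; arXiv:1901.09495.

[B] R. Bhatia, *Analysis of spectral variation and some inequalities*, Trans. Amer. Math. Soc. 272 (1982), 323–331.

[BDM] R. Bhatia, C. Davis, A. McIntosh, *Perturbation of spectral subspaces and solution of linear operator equations*, Linear Algebra Appl. 52/53 (1983), 45–67.

[BE] R. Bhatia, L. Elsner, *The Hoffman–Wielandt inequality in infinite dimensions*, Proc. Indian Acad. Sci. Math. Sci. 104 (1994), 483–494.

[C] A. P. Calderón, *Commutators of singular integral operators*, Proc. Nat. Acad. Sci. USA 53 (1965), 1092–1099.

[CGPU] A. Chattopadhyay, S. Giri, C. Pradhan, A. Usachev, *Trace formulas in higher dimensions*, arXiv:2303.13298.

[CSZ] M. Caspers, F. Sukochev, D. Zanin, *Weak type operator Lipschitz and commutator estimates for commuting tuples*, arXiv:1703.03089.

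[D] J. R. Dorronsoro, *A characterization of potential spaces*, Proc. Amer. Math. Soc. 95 (1985), 21–31.

[DS] G. David, S. Semmes, *Analysis of and on Uniformly Rectifiable Sets*, Amer. Math. Soc., 1993.

[HW] A. J. Hoffman, H. W. Wielandt, *The variation of the spectrum of a normal matrix*, Duke Math. J. 20 (1953), 37–39.

[J] P. W. Jones, *Rectifiable sets and the traveling salesman problem*, Invent. Math. 102 (1990), 1–15.

[K] M. G. Krein, *On the trace formula in perturbation theory*, Mat. Sb. 33 (1953), 597–626.

[L] V. B. Lidskii, *On the characteristic numbers of the sum and product of symmetric matrices*, Dokl. Akad. Nauk SSSR 75 (1950), 769–772.

[LKMV] M. S. Livšic, N. Kravitsky, A. S. Markus, V. Vinnikov, *Theory of Commuting Nonselfadjoint Operators*, Kluwer, 1995.

[MN] M. Malamud, H. Neidhardt, *Perturbation determinants and trace formulas for singular perturbations*, arXiv preprint, December 2012.

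[MNP] M. Malamud, H. Neidhardt, V. Peller, *Absolute continuity of spectral shift*, J. Funct. Anal. 276 (2019), 1575–1621; arXiv:1802.10243.

[PS] R. T. Powers, E. Størmer, *Free states of the canonical anticommutation relations*, Comm. Math. Phys. 16 (1970), 1–33.

[Sk] A. Skripka, *Trace formulas for multivariate operator functions*, Integral Equations Operator Theory 81 (2015), 559–580.

[Su] V. S. Sunder, *Distance between normal operators*, Proc. Amer. Math. Soc. 84 (1982), 483–484.
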